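\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\SL}{SL(2,\mathbb{R})}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\xx}{\mathbf{x}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Var}{Var}

\title{Hausdorff dimension of the set of mixing area-preserving flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider smooth area-preserving flows with only non-degenerate saddles and no saddle connections on a closed surface of genus $g\geq 2$. Ulcigrai proved that the mixing ones form a set of measure zero. We prove that this set has Hausdorff codimension exactly $1/2$, in every genus and inside every open set. In particular, mixing flows are dense and exist in genus two. This solves two problems of Chaika and Wright.
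\end{abstract}

\section{Definitions and Main Results}

\subsection{Multi-valued Hamiltonian flows and their periods}

Let $S$ be a closed connected oriented surface of genus $g\geq2$ with a smooth area form $\mu$ of mass one. A smooth closed $1$-form $\eta$ determines a vector field $v$ by $\mu(v,\cdot)=\eta$. Its flow $\{\varphi_t\}$ preserves $\mu$ and is called a \emph{multi-valued} (or \emph{locally}) \emph{Hamiltonian flow}. We say that $\eta$ is \emph{mixing} if $\mu(\varphi_tA\cap B)\to\mu(A)\mu(B)$ as $t\to\infty$, for all Borel sets $A,B$.

If all zeros of $\eta$ are non-degenerate saddles, there are $2g-2$ of them. Fix a set $\Sigma\subset S$ of this cardinality. Let $\UU$ be the space, with the $C^\infty$ topology, of closed forms which vanish exactly on $\Sigma$, have non-degenerate saddles there, and have no saddle connections. The corresponding flows are minimal. The size of a subset of $\UU$ is measured through the \emph{period map}
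\[
\Per:\UU\to H^1(S,\Sigma;\R)\cong\R^{4g-3},\qquad \Per(\eta)=[\eta].
\]
The main theorem of Ulcigrai \cite{Ul11} says that the periods of mixing forms have Lebesgue measure zero. Our main result is the following.

\begin{thm}\label{main}
For every $g\geq2$ and every non-empty open set $\mathcal V\subset\UU$,
\[
\dim_H\{\Per(\eta):\ \eta\in\mathcal V\text{ is mixing}\}=(4g-3)-\tfrac12 .
\]
\end{thm}

Chaika and Wright \cite{CW} constructed a mixing element of $\UU$ for $g=5$. They asked whether there is one for $g=2$, and what the Hausdorff dimension of the mixing set is in each genus. Theorem \ref{main} and Corollary \ref{ietcor} answer both questions. The two inequalities in Theorem \ref{main} come from Theorems \ref{upper} and \ref{lower} below.

\subsection{Special flows and mixing directions}

\paragraph{Interval exchange transformations.}
Let $T=(\lambda,\pi)$ be an interval exchange transformation (IET) of $I=[0,1)$, where $\pi$ is an irreducible permutation of $d\geq2$ symbols and $\lambda$ belongs to the unit simplex $\Delta_{d-1}$. Let $0=\beta_0<\dots<\beta_d=1$ be the endpoints of the exchanged intervals. The \emph{Keane condition} asks that $T^m\beta_i\neq\beta_j$ for $m\geq1$ and $0<i,j<d$. The points $T^{-m}\beta_i$, with $0\leq m<n$ and $0<i<d$, cut $I$ into a partition $\PP_n$ by half-open intervals. Let $\epsilon_n$ be the length of its shortest atom, a quantity introduced by Boshernitzan \cite{Bo}.

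\begin{defn}
The IET $T$ is \emph{well spaced} if it satisfies the Keane condition and, for some $c>0$, the set $\{k:2^k\epsilon_{2^k}\geq c\}$ has positive upper density.
\end{defn}

\paragraph{Special flows.}
Let $f$ be integrable on $I$ with $\inf f>0$. The \emph{special flow} over $T$ under $f$ moves the points of $\{(x,y):0\leq y<f(x)\}$ upwards at unit speed, with $(x,f(x))$ identified to $(Tx,0)$. We write $S_nf=\sum_{0\leq i<n}f\circ T^i$.

\begin{defn}\label{roof}
The roof $f$ has \emph{logarithmic singularities} if $f=f_0+f_1$, where $f_1$ has bounded variation and, for some $C_i^\pm\geq0$,
\[
f_0(x)=-C_i^+\log(x-\beta_{i-1})-C_i^-\log(\beta_i-x),\qquad \beta_{i-1}<x<\beta_i .
\]
They are \emph{symmetric} if $\sum_iC_i^+=\sum_iC_i^-$.
\end{defn}

\noindent The symmetric class contains the roofs of \cite[Theorem 1.2]{Ul11}.

\paragraph{Absence of mixing.}
The upper bound rests on an explicit condition on the base.

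\begin{thm}\label{upper}
If $T$ is well spaced, no special flow over $T$ with symmetric logarithmic singularities is mixing. For each irreducible $\pi$, the set of $\lambda\in\Delta_{d-1}$ for which $(\lambda,\pi)$ is not well spaced has Hausdorff dimension at most $(d-1)-\frac12$.
\end{thm}

\paragraph{Presence of mixing.}
At a saddle $p$, write the eigenvalues of the linearized vector field as $\pm1/C_p$, with $C_p>0$. Let $\HH$ be the stratum of area one translation surfaces of genus $g$ with $2g-2$ labelled simple zeros. Fix two distinct labels $p,p'$.

We say that $\eta\in\UU$ \emph{follows} a direction of $X\in\HH$ if there is a homeomorphism $S\to X$ which sends $\Sigma$ to the zeros, is a diffeomorphism elsewhere, and takes $\eta$ to a constant form vanishing on that direction. A direction is \emph{$(p,p')$-mixing} if it contains no saddle connection and every $\eta$ which follows it and has $C_p\neq C_{p'}$ is mixing. Such forms $\eta$ always exist: pull back the constant form by a diffeomorphism $S\to X$, and adjust the Jacobian at $p$.

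\begin{thm}\label{lower}
For almost every $X\in\HH$, the $(p,p')$-mixing directions in any non-empty open arc form a set of Hausdorff dimension $\frac12$.
\end{thm}

\begin{cor}\label{ietcor}
Let $\pi$ be an irreducible permutation of $d=4g-3$ symbols whose suspensions have genus $g$ and simple zeros. The set of $\lambda\in\Delta_{d-1}$ for which $(\lambda,\pi)$ is a first return map of a mixing element of $\UU$ has Hausdorff dimension $(d-1)-\frac12$.
\end{cor}

Our mixing flows have two saddles with different eigenvalues, which is an open and dense condition in $\UU$. In the subfamily where all the $C_p$ coincide we prove only the upper bound.

\subsection{Previous results and methods}

\paragraph{Typical flows.}
Over rotations, symmetric logarithmic singularities do not produce mixing, as Kochergin showed in \cite{Ko76,Ko07}. Scheglov \cite{Sch} treated typical flows in genus two with isomorphic saddles, and Ulcigrai \cite{Ul11} typical flows in all genera. Typical flows in $\UU$ are weakly mixing \cite{Ul09}, have singular spectrum \cite{FKU} and have disjoint rational rescalings \cite{BU}. These results exclude a null set and do not estimate its dimension. Asymmetric singularities, on the other hand, typically produce mixing \cite{SK,Ul07}.

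As in \cite{Ul11}, we prove absence of mixing by bounding Birkhoff sums of the derivative on Katok's rigidity sets \cite{Ka}. The cancellations are obtained differently: a convexity argument (\S\ref{cancel}) replaces Rauzy--Veech induction and needs no information about the bad scales.

\paragraph{Exceptional flows.}
The example of \cite{CW} is approximated by non-minimal flows whose components see a saddle asymmetrically. We borrow this idea. Here the asymmetry is created by cylinders of small area, which hide one sector at $p$ and one at $p'$ from most orbits.

The number $\frac12$ is familiar from non-unique ergodicity \cite{Ma92,Ch,CM} and from divergence on average \cite{AAEKMU,AM}. The dimension estimate in Theorem \ref{upper} is essentially contained in \cite{AAEKMU}. Trees of slits or cylinders are used for lower bounds in \cite{Ch,AM}. Wei \cite{We} uses horocycle returns of pairs of slits to stay at a fixed scale while constructing slowly divergent rays in genus two, and \S\ref{constr} uses a related device. We arrange every step to preserve a finite measure, so that no rate of equidistribution is needed.

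\section{Background on translation surfaces}

\subsection{Strata and sections}

The \emph{singular points} of a translation surface are its zeros and marked points, and $\sys X$ is the length of its shortest saddle connection. We write $|\cdot|$ for both length and area. The group $\SL$ acts on each stratum of area one surfaces. Put
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
h_u=\begin{pmatrix}1&u\\0&1\end{pmatrix}.
\]
We use the following known results.
\begin{itemize}
\item[(T1)] Each component of a stratum carries a finite $\SL$-invariant measure, in the Lebesgue class of period coordinates, for which $g_t$ is ergodic \cite{Ma82,Ve82}.
\item[(T2)] If $g_tX$ returns to a compact set for arbitrarily large $t$, the vertical flow of $X$ has no saddle connection and is uniquely ergodic \cite{Ma92}.
\item[(T3)] The number of saddle connections of length at most $1$ is integrable for the measure in (T1) \cite{Ve98,EM}.
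\item[(T4)] Let $0<\delta<1/4$ and $V=\max(1,\sys^{-1-\delta})$. There is $C$ such that, for all $X$ in the stratum and all $t\geq0$,
\[
\int_0^1V(g_th_uX)\,du\leq Ce^{-(1-2\delta)t}V(X)+C .
\]
This is the estimate of Eskin--Masur and Athreya, in the form of \cite[\S6]{AG}.
\end{itemize}
The stratum $\HH$ is connected. Indeed this holds without labels \cite{KZ}, and the labels can be permuted freely near a surface at which all the zeros collide.

Suppose $X$ has no vertical saddle connection. The zippered rectangles construction \cite{Ve82} gives a horizontal segment whose first return map is an IET with the Keane condition. Each $\beta_i$ lies on a vertical separatrix, and the lengths are the horizontal periods of an integral basis of relative homology. We call such a segment a \emph{standard section}.

Conversely, let $\lambda\in\R_+^d$ and $\tau_i=\pi(i)-i$. The polygon with sides $(\lambda_i,\tau_i)$ gives a surface $X_\lambda$ which suspends $(\lambda,\pi)$ in this way. We have $h_uX_\lambda=X_{\lambda+u\tau}$ as long as $\lambda+u\tau\in\R_+^d$.

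\subsection{Dimension of the set of IETs which are not well spaced}

We say that $X$ \emph{diverges on average} if $\{t\geq0:\sys(g_tX)\geq\kappa\}$ has density zero for every $\kappa>0$. The next lemma is a standard comparison (cf.\ \cite{MW,AAEKMU}).

\begin{lemma}\label{doa}
If the IET on a standard section of $X$ is not well spaced, then $X$ diverges on average.
\end{lemma}

\begin{proof}
Each $\beta_i$ is joined to a singular point by a fixed vertical segment. Flow a shortest atom of $\PP_n$ for $n$ returns. This gives an immersed open rectangle, and each of its vertical sides contains some $\beta_i$. For large $n$ it is thin enough to be prolonged along the two corresponding vertical segments. It then has a singular point on each vertical side. Hence $X$ has a saddle connection with holonomy $(O(\epsilon_n),O(n))$.

If $n\epsilon_n<c$, it follows that $\sys(g_tX)=O(\sqrt c)$ whenever $n\leq\sqrt c\,e^t\leq2n$. For every $c>0$, this applies to $n=2^k$ for a set of $k$ of density one.
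\end{proof}

\begin{prop}\label{dimprop}
The set of $\lambda\in\R^d_+$ such that $X_\lambda$ diverges on average has Hausdorff dimension at most $d-\frac12$.
\end{prop}

\begin{proof}
We follow the method of \cite{AAEKMU}, keeping the estimates uniform in $\lambda$. Fix $\delta$ and $V$ as in (T4), and a large $\ell$ with $e^{2\ell}\in\mathbb N$. Let $u$ be uniform in $[0,1)$, let $u_i$ be $u$ rounded down to a multiple of $e^{-2i\ell}$, and put $X_i=g_{i\ell}h_{u_i}X$. Then $g_{i\ell}h_uX=h_vX_i$, where $v$ is uniform in $[0,1)$ given $u_i$. By (T4),
\[
\mathbb E\,[V(X_{i+1})\mid u_i]\leq C_1\big(e^{-(1-2\delta)\ell}V(X_i)+1\big),
\]
with $C_1$ independent of $\ell$. So, if $K_n=\#\{i<n:V(X_i)\geq e^\ell\}$, the sequence $(2C_1)^{-n}e^{(1-2\delta)\ell K_n}V(X_n)$ is a supermartingale. Taking $e^{\delta\ell}\geq2C_1$, we get
\begin{equation}\label{ld}
\mathbb P\big(K_n\geq(1-\delta)n\big)\leq V(X)\,e^{-(1-4\delta)n\ell}.
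\end{equation}

Let $O$ be a small ball in $\R^d_+$ and $2O$ its double. Rescale the surfaces to area one. Let $\mathcal E_n(\kappa)$ be the set of $\lambda\in2O$ such that $\sys(g_{i\ell}X_\lambda)<\kappa$ for at least $(1-\delta)n$ indices $i<n$. Apply (\ref{ld}) on each line parallel to $\tau$. For small fixed $\kappa$, this shows that $\mathcal E_n(\kappa)$ has measure $O(e^{-(1-4\delta)n\ell})$.

A fixed triangulation gives piecewise affine maps $X_\lambda\to X_{\lambda'}$ whose derivatives are upper triangular and equal to $\mathrm{Id}+O(|\lambda-\lambda'|)$. If $|\lambda-\lambda'|\leq r_n:=e^{-2n\ell}$, their conjugates by $g_t$, $0\leq t\leq n\ell$, are uniformly bi-Lipschitz. So for some $\kappa'>0$ and all large $n$, the $r_n$-neighbourhood of $O\cap\mathcal E_n(\kappa')$ lies in $\mathcal E_n(\kappa)$. Therefore $O\cap\mathcal E_n(\kappa')$ is covered by at most $Cr_n^{-(d-1/2+2\delta)}$ balls of radius $2r_n$. If $\lambda\in O$ and $X_\lambda$ diverges on average, then $\lambda\in\mathcal E_n(\kappa')$ for all large $n$. Let $\delta\to0$.
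\end{proof}

The Keane condition fails only on countably many hyperplanes, and the set in Proposition \ref{dimprop} is a cone. Thus Lemma \ref{doa} and Proposition \ref{dimprop} prove the second assertion of Theorem \ref{upper}.

\section{Criteria for absence and presence of mixing}

Both criteria are versions of arguments of Kochergin \cite{Ko76,Ko75}. We normalize $\int f=1$, and in this section $\mu$ is Lebesgue measure under the graph of $f$.

\subsection{A condition for absence of mixing}

\begin{lemma}\label{nomix}
Suppose there are $\alpha,M>0$, sets $E_k\subset I$ with $|E_k|\geq\alpha$, integers $r_k\to\infty$ and reals $a_k$ such that $\sup_{E_k}|T^{r_k}x-x|\to0$ and $|S_{r_k}f-a_k|\leq M$ on $E_k$. Then the special flow is not mixing.
\end{lemma}

\begin{proof}
Let $m=\inf f$, and note that $a_k\to\infty$. Cut $I$ into $N$ equal intervals $J$. Put $A_J=J\times[0,m)$ and
\[
B_J=\{\varphi_t(x,0):\ \mathrm{dist}(x,J)\leq1/N,\ |t|\leq M+m\}.
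\]
For large $k$, the map $\varphi_{a_k}$ sends $(E_k\cap J)\times[0,m)$ into $B_J$. So $\sum_J\mu(\varphi_{a_k}A_J\cap B_J)\geq\alpha m$. But $\sum_J\mu(A_J)\mu(B_J)=O(1/N)$, and $N$ is arbitrary.
\end{proof}

\subsection{A condition for mixing}

\begin{rem}\label{stop}
If $n/N\to1$ in measure, then $S_nf_0'(x)-S_Nf_0'(x)=o(N\log N)$ in measure. Here $n$ may depend on $x$ and on a further variable.
\end{rem}

\noindent Indeed, off a set of measure $o(1)$, the first $2N$ iterates of $x$ stay at distance at least $1/(N\log N)$ from the $\beta_i$. On the remaining set, $\sum_{|i-N|\leq\gamma N}|f_0'\circ T^i|$ has integral $O(\gamma N\log N)$, for any fixed small $\gamma>0$.

\begin{lemma}\label{mix}
Let $T$ be ergodic and let $f$ have logarithmic singularities. If $S_Nf_0'/(N\log N)$ converges in measure to a constant $\alpha\neq0$, the special flow is mixing.
\end{lemma}

\begin{proof}
Fix $v\in\R$. For large $t$ put
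\[
N=\lfloor t\rfloor,\qquad h=\frac{v}{\alpha N\log N},\qquad \rho=\frac1{N\sqrt{\log N}} .
\]
Off a set of measure $o(1)$, the points $T^ix$, $i\leq2N$, are at distance at least $\rho$ from the $\beta_j$. For these $x$ we have $T^i(x+h)=T^ix+h$, since $h=o(\rho)$. Over the same set of $x$, the integral of
\[
\sum_{i<2N}\big|f(T^ix+h)-f(T^ix)-hf_0'(T^ix)\big|
\]
is $O(Nh^2/\rho+N|h|\Var f_1)=o(1)$.

Write $\varphi_t(x,y)=(T^nx,y')$. By ergodicity $n/N\to1$ almost everywhere. Remark \ref{stop} now gives $S_nf(x+h)-S_nf(x)\to v$ in measure. The point $(T^nx,y')$ has law $\mu$, and the boundary of the region under $f$ is null. Hence, off a set of measure $o(1)$,
\[
\varphi_{t+v}(x+h,y)=(T^nx+h,\ y'+o(1)).
\]
It follows that $\int(\phi\circ\varphi_{t+v}-\phi\circ\varphi_t)\,\psi\,d\mu\to0$ for continuous $\phi,\psi$ with compact support in the interior of the region. By density this holds for all $\phi,\psi\in L^2$. So every weak limit point of $\phi\circ\varphi_t$ is invariant under the flow, and by ergodicity it equals $\int\phi\,d\mu$.
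\end{proof}

\section{Upper bounds on Birkhoff sums of derivatives}

In this section $T$ is well spaced and $f$ has symmetric logarithmic singularities. The letter $C$ denotes varying constants which depend only on $T$ and $f$. Put $A_m=\frac1mS_m$. We truncate $f_0'$ by setting, on $[\beta_{i-1},\beta_i)$,
\[
F_k(x)=-\frac{C_i^+}{\max(x-\beta_{i-1},2^{-k})}+\frac{C_i^-}{\max(\beta_i-x,2^{-k})}.
\]
Direct integration gives
\begin{equation}\label{Fk}
\|F_{k+1}-F_k\|_1\leq C,\qquad \Big|\int F_k\Big|\leq C .
\end{equation}
The second inequality is the only use of symmetry.

\begin{prop}\label{cob}
There are $c,C>0$ and infinitely many $k$ such that, with $n=2^{k+1}$, we have $\epsilon_{4n}\geq c/n$ and
\[
F_k=u+G-G\circ T,\qquad \|u\|_1\leq C,\qquad\|G\|_1\leq Cn .
\]
\end{prop}

\subsection{Spacing of orbits}

\begin{lemma}\label{spacing}
Suppose $\epsilon_{4n}\geq c/n$.
\begin{itemize}
\item[(i)] For each $x$, the points $T^ix$, $0\leq i<n$, are $c/n$-separated.
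\item[(ii)] If $|x-y|<c/n$, then $x$ and $y$ lie in one atom of $\PP_{2n}$ or in one atom of $T^{2n}\PP_{2n}$.
\item[(iii)] If $v$ is $Ln$-Lipschitz on each atom of $\PP_{3n}$ and $n/2\leq m\leq n$, then $\sup|A_mv|\leq\frac2c\|v\|_1+cL$.
\end{itemize}
\end{lemma}

\begin{proof}
For $1\leq m\leq2n$, the atoms of $\PP_m\vee T^m\PP_m=T^m\PP_{2m}$ are intervals of length at least $c/n$. If $x$ lies in the atom $[a,b)$ of $\PP_m$, then $T^mx-x=T^ma-a$. This is a non-zero difference of endpoints of those intervals, which gives (i).

The interior endpoints of $\PP_{2n}$ are non-positive iterates of $\beta_1,\dots,\beta_{d-1}$. Those of $T^{2n}\PP_{2n}$ are positive iterates, since $0=T\beta_i$ for some $i>0$. By the Keane condition the two sets are disjoint. At most one of these points separates $x$ from $y$, which gives (ii).

For (iii), take an interval $J\ni x$ of length $c/n$ in an atom of $\PP_{4n}$. Each $T^iJ$, $i<n$, lies in an atom of $\PP_{3n}$, so $|v(T^ix)|\leq\frac nc\int_{T^iJ}|v|+cL$. By (i) these intervals are disjoint. Average over $i<m$.
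\end{proof}

The next lemma says that, at such a scale, an almost invariant function is almost constant.

\begin{lemma}\label{poincare}
Suppose $\epsilon_{4n}\geq c/n$, and let $u$ be $Ln$-Lipschitz on each atom of $\PP_n$, with $L>0$. Put $\rho=\max_{0\leq i\leq2n}\|u\circ T^i-u\|_1$. Then $\|u-\int u\|_1\leq K(L+\rho)$, where $K$ depends only on $c$.
\end{lemma}

\begin{proof}
The function $\bar u=A_nu$ is $Ln$-Lipschitz on the atoms of $\PP_{2n}$, and $\|\bar u-u\|_1\leq\rho$. Lemma \ref{spacing}(iii), applied to $u\circ T^i-u$, gives
\[
\sup|\bar u\circ T^i-\bar u|\leq2\rho/c+2cL,\qquad0\leq i\leq2n .
\]
Let $|x-y|<c/n$. By Lemma \ref{spacing}(ii), the Lipschitz bound applies either to $x,y$ or to $T^{-2n}x,T^{-2n}y$. Hence $|\bar u(x)-\bar u(y)|\leq b:=4\rho/c+5cL$.

In particular, the range of $\bar u$ has no gap longer than $b$. Moreover, for each $x$ the set $\{|\bar u-\bar u(x)|\leq2b\}$ contains the $c/2n$-neighbourhoods in $I$ of the points $T^ix$, $i<n$. So it has measure at least $c/2$. Thus $\bar u$ takes at most $2/c$ values which are pairwise more than $4b$ apart. Its oscillation is therefore $O(b/c)$, and the lemma follows.
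\end{proof}

\subsection{Cancellations}\label{cancel}

\begin{proof}[Proof of Proposition \ref{cob}]
Let $\Phi(y)=2|y|-4(\sqrt{1+|y|}-1)$. This function is non-negative and $2$-Lipschitz, and
\[
|y|-1\leq\Phi(y)\leq2|y|,\qquad\Phi''(y)=(1+|y|)^{-3/2}.
\]
Put $Q_k=A_{2^k}\cdots A_2A_1$ and
\[
u_k=Q_kF_k,\qquad e_k=\int\Phi(u_k),\qquad \mathcal D_k=e_k-\int\Phi(A_{2^{k+1}}u_k).
\]
By convexity $\mathcal D_k\geq0$. Since $u_{k+1}=A_{2^{k+1}}u_k+Q_{k+1}(F_{k+1}-F_k)$, (\ref{Fk}) gives
\begin{equation}\label{energy}
|e_{k+1}-e_k+\mathcal D_k|\leq C .
\end{equation}

\emph{Choice of the scales.} Summing (\ref{energy}), we get $\sum_{k<K}\mathcal D_k\leq CK$ for all $K\geq1$. Consider the condition
\begin{equation}\label{maximal}
\sum_{i=j}^k\mathcal D_i\leq M(k-j+1)\qquad\text{for all }0\leq j\leq k .
\end{equation}
The indices $k<K$ at which it fails can be covered, greedily from the largest one, by disjoint intervals on which the mean of $\mathcal D_i$ exceeds $M$. So there are at most $CK/M$ of them. Since $T$ is well spaced, we can fix $c$ and $M$ such that infinitely many $k\geq1$ satisfy both (\ref{maximal}) and $\epsilon_{4n}\geq c/n$, where $n=2^{k+1}$.

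Fix such a $k$ and write $u=u_k$. By (\ref{energy}) and (\ref{maximal}), $e_j\leq e_k+C(k-j+1)$ for $j\leq k$. Together with (\ref{Fk}), this gives
\begin{equation}\label{past}
\|Q_jF_k\|_1\leq2\|u\|_1+C(k-j+1),\qquad0\leq j\leq k .
\end{equation}

\emph{The bound on $u$.} Both $u$ and $Q_{k-1}F_k$ have the form $\sum_{i<n}w_iF_k\circ T^i$ with $0\leq w_i\leq4/n$. We have $|F_k'(x)|\leq C\min(n^2,\max_j|x-\beta_j|^{-2})$. So Lemma \ref{spacing}(i) gives $\sum_{i<n}|F_k'(T^ix)|\leq Cn^2$, and both functions are $Cn$-Lipschitz on the atoms of $\PP_n$. Since $u=A_{n/2}Q_{k-1}F_k$, Lemma \ref{spacing}(iii) and (\ref{past}) give
\begin{equation}\label{supb}
U:=1+\sup|u|\leq C(1+\|u\|_1).
\end{equation}
The function $\Phi(y)-\frac12U^{-3/2}y^2$ is convex for $|y|\leq\sup|u|$. Hence
\[
\|u\|_2^2-\|A_nu\|_2^2\leq2U^{3/2}\mathcal D_k\leq CU^{3/2}.
\]
For $|z|=1$ and $0\leq i\leq2n$ we have
\[
|1-z^i|^2\leq4\min(1,n^2|1-z|^2)\leq C\Big(1-\Big|\frac1n\sum_{j<n}z^j\Big|^2\Big).
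\]
By the spectral theorem, $\|u\circ T^i-u\|_2\leq CU^{3/4}$ for $0\leq i\leq2n$. Lemma \ref{poincare} and (\ref{Fk}) now give $\|u\|_1\leq CU^{3/4}$. Comparing with (\ref{supb}), we conclude that $U\leq C$.

\emph{The bound on $G$.} For any $v$ we have $v-A_mv=H-H\circ T$, where $H=\frac1m\sum_{i<m}S_iv$ satisfies $\|H\|_1\leq m\|v\|_1$. Apply this to each term of
\[
F_k-u=\sum_{j<k}\big(Q_jF_k-A_{2^{j+1}}Q_jF_k\big).
\]
By (\ref{past}), we obtain $G$ with $\|G\|_1\leq C\sum_{j<k}2^j(k-j+1)\leq Cn$.
\end{proof}

\subsection{Rigidity sets and proof of absence of mixing}

\begin{proof}[Proof of Theorem \ref{upper}]
Only the first assertion remains. Take $k,n,u,G$ from Proposition \ref{cob}. Let $J_1$ be the middle third of an interval of length $c/n$ contained in an atom of $\PP_n$. The intervals $T^iJ_1$, $i<n$, are disjoint by Lemma \ref{spacing}(i).

Inducing on $J_1$ cuts it into at most $d+2$ intervals, on each of which the return time and the itinerary up to that time are constant. Let $r\geq n$ be the return time of the longest one, and let $J$ be its middle third. Then $|J|\geq1/(Cn)$, so $E=\bigcup_{i<n}T^iJ$ has measure at least $1/C$. On $E$ we have $T^ry=y+\delta$ for a constant $\delta$ with $|\delta|\leq c/n$.

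Let $W$ be the set of points at distance at least $|J|$ from all the $\beta_i$. It contains the intervals $T^iJ_1$ for $i<n$, and also the disjoint intervals $T^iJ$ for $i<r$. Write
\[
f_0'=w+G-G\circ T,\qquad w=u+f_0'-F_k .
\]
Then $\int_W|w|\leq C$. Define on $E$
\[
\Psi(y)=S_rf(y)+\int_y^{y+\delta}G .
\]
On $J$, the function $\Psi-S_rf_1$ is absolutely continuous with derivative $S_rw$. So the oscillation of $\Psi$ on $J$ is at most $\int_W|w|+\Var f_1$. For $y\in T^iJ$ with $i<n-1$,
\[
\Psi(Ty)-\Psi(y)=\int_y^{y+\delta}w+f_1(y+\delta)-f_1(y).
\]
Here $y$ and $y+\delta$ both lie in $T^iJ_1$. So along an orbit the absolute values of these increments also sum to at most $\int_W|w|+\Var f_1$. Hence $|\Psi-a|\leq C$ on $E$, for some $a\in\R$.

Finally, $\int_E|\Psi-S_rf|\leq|\delta|\,\|G\|_1\leq C$. By Markov's inequality, $|S_rf-a|\leq C$ on at least half of $E$. Lemma \ref{nomix} applies.
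\end{proof}

\section{Growth of Birkhoff sums of derivatives}\label{growth}

Let $X\in\HH$. A \emph{segment} is a straight path with no zero in its interior. Lengths and crossings are counted with multiplicity. For a subset $\sigma$ of a horizontal segment, let $N_t(\sigma)(z)$ be the number of times the vertical orbit of $z$ meets $\sigma$ during $[0,t)$. Then
\begin{equation}\label{flux}
\int_XN_t(\sigma)=t|\sigma| .
\end{equation}
A \emph{prong} is a horizontal ray issuing from a zero. Each zero has two right-going and two left-going prongs. We write $\sigma[r]$ for the initial part of length $r$ of a prong $\sigma$.

\begin{defn}\label{hiding}
A \emph{hiding sequence} on $X$ consists of cylinders $Z_k$ with core holonomies $(\delta_k,q_k)$, where $q_k$ increases to infinity, of numbers $\theta_k>0$, and of non-decreasing numbers $E_k\geq2$, such that
\begin{equation}\label{scales}
\log q_{k+1}\sim\log q_k,\quad
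\log E_k=o\Big(\log\frac{q_{k+1}}{q_k}\Big),\quad
\theta_k=o\Big(\log\frac{\log q_{k+1}}{\log q_k}\Big),
\end{equation}
and such that the following hold for all large $k$.
\begin{itemize}
\item[(H1)] $|Z_k|\leq\theta_k$ and $|\delta_k|\leq2/q_{k+1}$.
\item[(H2)] For $r=1/(E_kq_k)$, the cylinder $Z_k$ contains $\sigma[r]$ for one left-going prong at $p$ and one right-going prong at $p'$. It misses $\sigma[r]$ for all other prongs.
\item[(H3)] Every horizontal segment $\sigma$ with $|\sigma|\geq E_k/q_{k+1}$ satisfies
\[
|\sigma\cap(Z_k\triangle Z_{k+1})|\leq4\theta_k|\sigma| .
\]
\item[(H4)] For the same $\sigma$ and all $t\geq E_kq_{k+1}$,
\[
\big\|\,t^{-1}N_t(\sigma\setminus Z_{k+1})-|\sigma\setminus Z_{k+1}|\,\big\|_{L^1(X)}\leq4\theta_k|\sigma| .
\]
\end{itemize}
\end{defn}

Suppose a positive constant is attached to each zero, in particular $C_p$ to $p$ and $C_{p'}$ to $p'$. The \emph{weight} $w_\sigma$ of a prong is the constant of its zero, with sign $+$ if $\sigma$ is left-going and $-$ otherwise. Thus $\sum_\sigma w_\sigma=0$. Fix a small $r_0>0$ and put
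\[
\mathcal S_t=\int_0^{r_0}\sum_\sigma w_\sigma N_t(\sigma[r])\,\frac{dr}{r^2}.
\]
A crossing of $\sigma$ at distance $\rho<r_0$ from its zero contributes $w_\sigma(1/\rho-1/r_0)$. So $\mathcal S_t$ is a geometric form of the Birkhoff sums of $f_0'$.

\begin{prop}\label{shear}
If $X$ has a hiding sequence, its vertical flow is ergodic, and $\mathcal S_t/(t\log t)\to C_{p'}-C_p$ in measure.
\end{prop}

\begin{proof}
Let $A$ be an invariant set. Integrating (H4) over $A$, we get
\[
\big|\,|\sigma\cap A|-|\sigma||A|\,\big|\leq4\theta_k|\sigma|+2|\sigma\cap Z_{k+1}| .
\]
Integrate over the horizontal segments of a rectangle $Q$ and let $k\to\infty$. By (H1), $|Q\cap A|=|Q||A|$ for every $Q$. This proves ergodicity.

Fix $0<\gamma<1$. For large $t$ define $l$ by $q_{l+1}\leq t<q_{l+2}$. Let $X_t$ be the set of points whose orbit up to time $t$ misses $Z_{l+2}$ and all the segments $\sigma[1/(t\log t)]$. Its complement has area at most
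\[
|Z_{l+2}|+t|\delta_{l+2}|+O(1/\log t)=o(1).
\]
On $X_t$, only $r\in[1/(t\log t),r_0]$ contributes to $\mathcal S_t$. Call $r$ \emph{good} if
\[
E_k/q_{k+1}\leq r\leq1/(E_kq_k)\quad\text{for some $k<l$ with $q_k\geq t^\gamma$.}
\]
By (\ref{scales}), the good $r$ have $dr/r$-measure $(1-\gamma+o(1))\log t$. The other $r$ in our range have measure $(\gamma+o(1))\log t$. By (\ref{flux}), the contribution of the latter has $L^1$ norm $O(\gamma t\log t)$.

Let $r$ be good, with index $k$. By (\ref{scales}), $\sum_{i=k}^{l+1}\theta_i=o(1)$ uniformly in $r$, and $E_i/q_{i+1}$ is eventually decreasing. So (H3) applies to $\sigma[r]$ at every index $i\geq k$, and
\[
|\sigma[r]\cap(Z_k\triangle Z_l)|+|\sigma[r]\cap(Z_l\triangle Z_{l+2})|=o(r).
\]
On $X_t$ we have
\[
N_t(\sigma[r])=N_t(\sigma[r]\setminus Z_l)+N_t\big(\sigma[r]\cap Z_l\setminus Z_{l+2}\big).
\]
The last term has $L^1$ norm $o(tr)$, by (\ref{flux}). To the first we apply (H4) at index $l-1$, which is allowed because $t\geq q_{l+1}\geq E_{l-1}q_l$. Thus, uniformly in good $r$,
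\[
N_t(\sigma[r])=t\,|\sigma[r]\setminus Z_k|+o(tr)\quad\text{in }L^1(X_t).
\]
By (H2), and since the weights sum to zero,
\[
\sum_\sigma w_\sigma|\sigma[r]\setminus Z_k|=(C_{p'}-C_p)\,r .
\]
So the good $r$ contribute $(1-\gamma)(C_{p'}-C_p)\,t\log t+o(t\log t)$ in $L^1(X_t)$. Let $\gamma\to0$.
\end{proof}

\section{Construction of hiding sequences}\label{constr}

\subsection{Slit tori}

A \emph{splitting} presents $X\in\HH$ as follows. A surface $Y$ of genus $g-1$ and a torus $\TT=\R^2/\Lambda$ are slit along embedded segments which avoid the zeros and have the same holonomy $s$. They are then glued crosswise. The initial point of the slit becomes $p$ and its final point becomes $p'$. We regard $p,p'$ as marked points of $Y$.

A primitive vector $c\in\Lambda$ is \emph{admissible} if $0<s\wedge c<|\TT|$, where $\wedge$ is the determinant. The slit torus is then the disjoint union of an open cylinder $Z$ with core $c$ and a closed parallelogram $P$ with sides $s,c$ and area $s\wedge c$. Looking in the direction of $c$, the cylinder is bounded on the left by a loop at $p'$ and on the right by a loop at $p$. In particular $Z$ determines $c$. The flow in direction $c$ on $X\setminus Z$ is the flow on $Y$, delayed by $|c|$ at each crossing of the slit.

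Call $X$ \emph{generic} if it has no non-trivial translation automorphism and the following holds for every splitting and every admissible $c$. When $Y$ is rescaled to area one and rotated so that $c$ points upwards, its forward $g_t$-orbit is dense in a component of its stratum.

The periods of $Y$ and of $\TT$ together are period coordinates for $X$. So (T1) and Fubini's theorem show that almost every $X$ is generic. Genericity is $\SL$-invariant, because $g_t\Gamma g_{-t}$ converges as $t\to+\infty$ when $\Gamma$ is lower triangular. In the rest of this section all surfaces in $\HH$ are generic. By (T2), the flow on $Y$ in an admissible direction is then uniquely ergodic and has no saddle connection.

\begin{lemma}\label{resplit}
Let $Z$ be the cylinder of an admissible vector $c$. Then $Z$ also arises from splittings in which $s\wedge c$ is arbitrarily small.
\end{lemma}

\begin{proof}
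Assume $c=(0,1)$. Consider embedded rectangles with horizontal and vertical sides, containing no zero, with $p$ in the interior of the left side and $p'$ in the interior of the right side. Such rectangles exist on a non-empty open subset of the component of $Y$, since marked points can be moved freely. By density of the orbit, $Y$ contains such rectangles of arbitrarily small width $w$, with $p,p'$ at distance at least $1$ from the corners.

The slit leaves $p$ towards the right, reaches $p'$ from the left, and meets the rectangle in parallel segments. Insert the corresponding parts of $P$ and trim the top and the bottom. We obtain an embedded open rectangle of width $w$ in $X\setminus Z$. Its left side contains the loop at $p$, and its right side contains the loop at $p'$. The convex hull of the two loops is a parallelogram $P'$ of area $w$. Its other two sides are saddle connections from $p$ to $p'$ with equal holonomy. They bound the slit torus $Z\cup P'$, and cutting along them gives the required splitting.
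\end{proof}

\begin{defn}
A \emph{node} $\nn$ on $X$ is a splitting together with an ordered basis $(c^-,c^+)$ of $\Lambda$ made of admissible vectors. The corresponding cylinders $Z^-,Z^+$ are its \emph{first} and \emph{second} cylinder. We put $D=c^-\wedge c^+$, so that $|D|=|\TT|<1$. The node is \emph{$\theta$-thin} if $|\TT|\leq\theta$ and $s\wedge c^\pm\leq\theta|\TT|$. It is \emph{normalized} if $c^+=(0,1)$ and $c^-=(D,0)$.
\end{defn}

\subsection{Estimates at one node}

\begin{lemma}\label{local}
For each normalized $\theta$-thin node on $X$ there is $B\geq1$ such that, for all $\Gamma\in\SL$ with $\|\Gamma-\mathrm{Id}\|\leq1/B$, the following hold on $\Gamma X$.
\begin{itemize}
\item[(i)] $Z^+$ contains $\sigma[1/B]$ for one left-going prong at $p$ and one right-going prong at $p'$, and misses it for all other prongs.
\item[(ii)] $|\sigma\cap(Z^-\triangle Z^+)|\leq4\theta|\sigma|$ for every horizontal segment with $|\sigma|\geq B$.
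\item[(iii)] $\|t^{-1}N_t(\sigma\setminus Z^+)-|\sigma\setminus Z^+|\,\|_1\leq4\theta|\sigma|$ for the same $\sigma$ and all $t\geq B$.
\end{itemize}
\end{lemma}

\begin{proof}
We show that each property holds for all large $B$. We view horizontal segments of $\Gamma X$ as segments of small slope in $X$.

(i) Near $p$, the cylinder $Z^+$ is a half-disc lying to the left. Near $p'$ it is a half-disc lying to the right. It stays away from the other zeros.

(ii) We may assume $\theta\leq1/4$. Let $P^\pm$ be the parallelograms of $c^\pm$. Then $Z^-\setminus Z^+\subset P^+$ and $Z^+\setminus Z^-\subset P^-$. Cut $\sigma$ where it crosses $\partial Z^-$. The length of a complete crossing of $Z^-$ tends to infinity as the slope tends to zero. So the number of pieces is $o(|\sigma|)$ as $B\to\infty$.

A piece of length $\ell$ in $Z^-$ is a geodesic of $\TT$, which crosses $Z^+$ and $P^+$ periodically. Its length in $P^+$ is at most $\theta\ell+O(1)$.

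Now consider $X\setminus Z^-$, in which $P^-$ has relative area less than $\theta$. By unique ergodicity on $Y$, an exactly horizontal segment of length $\ell$ in $X\setminus Z^-$ has length at most $\theta\ell+O(1)$ in $P^-$. Take a limit of segments of length $\ell$ in $X\setminus Z^-$ whose slopes tend to zero. At each zero, the limit path makes an angle $\pi$ on a side lying in $X\setminus Z^-$. The two ends of a boundary loop of $Z^-$ make an angle $3\pi$ there, and $Y$ has no horizontal saddle connection. So the limit consists of at most two horizontal segments and at most one boundary loop.

Since $P^-$ is closed, we can therefore fix $\ell_0$ such that every segment in $X\setminus Z^-$ of length $\ell_0$ and sufficiently small slope has length at most $2\theta\ell_0$ in $P^-$. A piece of any length $\ell$ then contributes at most $2\theta\ell+\ell_0$. Summing over the pieces gives (ii).

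(iii) By subdivision, it suffices to prove the inequality for $1\leq|\sigma|\leq2$. Suppose it fails for $\Gamma_m\to\mathrm{Id}$, segments $\sigma_m$ and times $t_m\to\infty$. Along a subsequence, $\sigma_m$ converges to a finite concatenation $\sigma$ of horizontal segments. Since $\partial Z^+$ is vertical, $|\sigma_m\setminus Z^+|\to|\sigma\setminus Z^+|$. For fixed $t$, the functions $N_t(\sigma_m\setminus Z^+)$, computed on $\Gamma_mX$, converge almost everywhere to $N_t(\sigma\setminus Z^+)$. Their integrals converge by (\ref{flux}), so they converge in $L^1$.

The vertical flow on $X\setminus Z^+$ is ergodic. Hence in $L^1$, as $t\to\infty$,
\[
t^{-1}N_t(\sigma\setminus Z^+)\longrightarrow|\sigma\setminus Z^+|\,\frac{\mathbf 1_{X\setminus Z^+}}{1-|Z^+|}.
\]
The limit is within $2\theta|\sigma|$ of the constant $|\sigma\setminus Z^+|$. So for some fixed $t$ and all large $m$, the inequality holds for $\sigma_m$ with $3\theta$ in place of $4\theta$. The function
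\[
t\mapsto\big\|N_t(\sigma_m\setminus Z^+)-t|\sigma_m\setminus Z^+|\,\big\|_1
\]
is subadditive and at most $4t$. Therefore the inequality holds with $4\theta$ at $t_m$ for large $m$, a contradiction.
\end{proof}

The set of nodes for which a given $B$ works is the complement of a projection of a Borel set. So $B$ can be chosen measurably.

\subsection{Measure-preserving moves between nodes}

Splittings persist under small deformations, so the space of nodes projects locally homeomorphically to $\HH$. Each surface carries countably many nodes. Give a set of nodes the measure $\int_\HH\#\{\text{its elements on }X\}\,dX$.

The group $\SL$ acts freely on nodes and preserves this measure. Let $\NN$ be the set of orbits, which we call \emph{classes}. Any measurable choice of representatives writes the measure as $\mathrm{Haar}\times\nu$, for a non-zero $\sigma$-finite measure $\nu$ on $\NN$. Since $\SL$ is unimodular, $\nu$ does not depend on the choice.

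A \emph{move} is a measurable equivariant map, defined on an invariant set of nodes, which sends each node to a node \emph{on the same surface}. We use the same letter for the map it induces on classes. An injective move preserves the number of nodes on each surface, so it preserves $\nu$. By the Lusin--Novikov theorem, the domain of any move is, modulo null sets, a countable union of invariant sets on which the move is injective. One example is the involution $\iota$ which exchanges $c^-$ and $c^+$.

\begin{lemma}\label{chain}
There are moves $\Pi_0=\mathrm{id},\Pi_1,\Pi_2,\dots$, defined on all nodes, such that for $j\geq1$ the node $\Pi_j\nn$ is $(4/j)$-thin and its first cylinder is the second cylinder of $\Pi_{j-1}\nn$.
\end{lemma}

\begin{proof}
Let the second cylinder of $\Pi_{j-1}\nn$ have core $c^-$ and area $A$. Assume inductively that $A\leq3/(j+2)$. By Lemma \ref{resplit}, this cylinder arises from a splitting with $b:=s\wedge c^-<A/(j+3)$. Then $|\TT|=A+b\leq4/j$.

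As $c^+$ runs over the vectors completing $c^-$ to a positive basis, $s\wedge c^+$ runs over a coset of $b\mathbb Z$. Choose $c^+$ with
\[
\frac A{j+3}+b\leq s\wedge c^+<\frac A{j+3}+2b .
\]
Then $0<s\wedge c^\pm<3|\TT|/(j+3)$, so we have a $(4/j)$-thin node. Its second cylinder has area at most $A-A/(j+3)\leq3/(j+3)$. The choices are among countably many possibilities. They can be made measurably for normalized $\nn$ and extended equivariantly.
\end{proof}

Let $\nn,\nn'$ be nodes on one surface with the same first cylinder. Their \emph{twist} is the real number defined by
\begin{equation}\label{twist}
\frac{c^+(\nn')}{D(\nn')}-\frac{c^+(\nn)}{D(\nn)}=\tw(\nn,\nn')\,c^- .
\end{equation}
It is additive and $\SL$-invariant. Call $G\subset\NN$ \emph{separated} if $|\tw(\nn,\nn')|$ has a positive lower bound over all such pairs $\nn\neq\nn'$ with classes in $G$.

\begin{lemma}\label{return}
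The space $\NN$ is a countable union of separated sets. Let $G$ be measurable and separated, and fix a sign $\pm$. There is a move $R$, defined almost everywhere on $G$, which maps $G$ to itself and preserves both $\nu$ and the first cylinder, such that $\tau(\nn)=\pm\tw(\nn,R\nn)$ is integrable on $G$ and has a positive lower bound.
\end{lemma}

\begin{proof}
In this proof, represent each class by the node with $c^-=(1,0)$ and $c^+$ vertical. If $\nn$ is a representative and $\tw(\nn,\nn')=t$, then $h_{-t}\nn'$ is a representative. Suppose that both classes are near a given one and that $t$ is small. Then $\nn$ and $\nn'$ are nearby nodes on the same surface, so they coincide. Thus every class has a separated neighbourhood.

Let $\tau(\nn)\in(0,\infty]$ be the least positive value of $\pm\tw(\nn,\nn')$ with the class of $\nn'$ in $G$. When it is finite, let $R\nn$ be the node which attains it. By separation, $R$ is well defined and injective, and $\tau$ has a positive lower bound.

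For $v\neq0$ choose $\Gamma_v\in\SL$, continuously in $v$, with $\Gamma_v(1,0)=v$. In the coordinates $\Gamma_vh_t$, Haar measure is a multiple of $dv\,dt$. Consider the nodes
\[
\Gamma_vh_{\mp t}\nn,\qquad0<|v|\leq1,\quad0\leq t<\tau(\nn),
\]
where $\nn$ represents a class in $G$. This set has measure $\mathrm{const}\cdot\int_G\tau\,d\nu$.

Suppose two of these nodes, with parameters $t\geq t'$, lie on one surface and have the same first cylinder. They have the same $v$, and the twist from the first to the second is $\pm(t-t')$. Since $t-t'<\tau(\nn)$, we get $t=t'$, and the nodes coincide. So on each surface there are no more of these nodes than cylinders of circumference at most $1$. By (T3), $\int_G\tau\,d\nu<\infty$. Hence $R$ is defined almost everywhere. Being injective, it preserves $\nu$.
\end{proof}

\subsection{A random sequence of nodes}

\begin{prop}\label{tree}
There is a set of classes of positive $\nu$-measure with the following property. If $X$ carries a normalized node in one of these classes, then the set of $u\in[-1,1]$ for which $h_{-u}X$ has a hiding sequence has Hausdorff dimension at least $\frac12$.
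\end{prop}

We will alternate the involution $\iota$ with a random power of a return move, and occasionally pass from $\Pi_{j-1}$ to $\Pi_j$. The random powers play the role of the entries of a continued fraction.

\begin{proof}
\emph{Pieces.} Fix $\Omega\subset\NN$ of finite positive measure, and scale $\nu$ so that $\nu(\Omega)=1$. For each $j\geq1$, partition $\Omega$, modulo null sets, into countably many \emph{pieces of level $j$}. We require that each piece $W$ has positive measure and satisfies the following, for some number $b(W)<\infty$.
\begin{itemize}
\item $\Pi_j$ is injective on $W$. Each of the sets $G=\Pi_jW$ and $G=\iota\Pi_jW$ is separated, and $D$ has constant sign on it.
\item On both sets $G$, the function $1/|D|$ and the constant $B$ of Lemma \ref{local} for $\theta=4/j$ are at most $b(W)$. On $W$ we have $|\tw(\iota\Pi_{j-1}\nn,\Pi_j\nn)|\leq b(W)$.
\item Let $R_G,\tau_G$ be given by Lemma \ref{return}, with the sign that $D$ has on $G$. Then $\tau_G\geq1/b(W)$, and the mean of $\tau_G$ on $G$ is at most $b(W)$.
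\end{itemize}
The first two requirements are met by refining the partition. The third is then met by increasing $b(W)$. Choose increasing $b_j\geq16$ such that the pieces of level $j$ with $b(W)>b_j$ have total measure less than $2^{-j-2}$.

\smallskip
\emph{Scales.} Given $t_1>0$ and integers $1=k_1<k_2<\cdots$ with odd consecutive differences, put $j(k)=j$ for $k_j\leq k<k_{j+1}$, and
\begin{gather*}
\theta_k=4/j(k),\qquad E_k=2^kb_{j(k)},\\
L_k=t_k/\sqrt{j(k)},\qquad t_{k+1}=t_k+L_k,\qquad M_k=\lceil e^{L_k}\rceil .
\end{gather*}
While $j(k)$ is constant, $t_k$ grows exponentially and $\log E_k$ grows linearly. So we can choose $t_1,k_2,k_3,\dots$ successively so large that
\begin{equation}\label{slow}
L_k\geq100\,j(k)\log E_k\qquad\text{for all }k\geq1 .
\end{equation}
In particular $M_k\geq E_k^{100}$.

\smallskip
\emph{The process.} Let $\Theta_0=\mathrm{id}$, and $\Theta_k=\iota^{k-k_j}\Pi_j$ with $j=j(k)$. Let $\xx_0$ be a normalized node, on a surface $X$, whose class has law $\nu|_\Omega$. Let $m_k$ be uniform on the integers of $[M_k,2M_k)$, with $\xx_0,m_1,m_2,\dots$ independent. We define nodes $\xx_k$ on $X$ with classes in $\Omega$, and put $\nn_k=\Theta_k\xx_k$.

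Given $\xx_{k-1}$, let $W$ be the piece of level $j(k)$ containing its class, and let $G=\Theta_kW$. Let $\xx_k$ be the node with class in $W$ such that
\[
\Theta_k\xx_k=R_G^{\,m_k}\,\Theta_k\xx_{k-1}.
\]
For each value of $m_k$, the map $\xx_{k-1}\mapsto\xx_k$ preserves $\nu|_\Omega$. So the class of every $\xx_k$ has law $\nu|_\Omega$. The piece $W$ does not change while $j(k)$ is constant.

If $k$ is not one of the $k_j$, then $\Theta_k\xx_{k-1}=\iota\nn_{k-1}$. If $k=k_j$, then $\nn_{k-1}=\Pi_{j-1}\xx_{k-1}$ by the parity assumption, and $\Theta_k\xx_{k-1}=\Pi_j\xx_{k-1}$. In both cases the first cylinder of $\nn_k$ is the second cylinder of $\nn_{k-1}$. Call it $Z_k$, and call its core $c_k$. Thus $\nn_k$ has basis $(c_k,c_{k+1})$. Let $D_k=c_k\wedge c_{k+1}$.

Let $\mathcal T_k$ be the sum of the $m_k$ values of $\tau_G$ used at step $k$. Call an outcome \emph{regular} if for all $k\geq1$
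\[
b(W)\leq b_{j(k)}\qquad\text{and}\qquad\mathcal T_k\leq2^{k+2}\,b(W)\,m_k .
\]
By the choice of $b_j$ and Markov's inequality, this event has probability at least $1/2$. So for a set of $\xx_0$ of positive measure, the regular sequences $(m_k)$ have positive probability. Fix such an $\xx_0$.

\smallskip
\emph{Regular sequences give hiding sequences.} By (\ref{twist}),
\[
c_{k+1}=a_kc_k-\frac{D_k}{D_{k-1}}c_{k-1},\qquad a_k=D_k\tw(\iota\nn_{k-1},\nn_k).
\]
Write $b=b_{j(k)}$. Our choice of signs gives $\big|a_k-|D_k|\mathcal T_k\big|\leq b$. Hence
\[
M_k/b^2-b\leq a_k\leq8E_kM_k+b .
\]
Let $q_k$ be the vertical component of $c_k$, so that $q_0=0$ and $q_1=1$. For $k\geq2$ we have $|D_k/D_{k-1}|\leq b$. By induction,
\begin{equation}\label{qk}
M_kE_k^{-2}\leq q_{k+1}/q_k\leq M_kE_k^2\qquad(k\geq1).
\end{equation}
By (\ref{slow}), $\log(q_{k+1}/q_k)\sim L_k$ and $\log q_k\sim t_k$. Thus $\log q_{k+1}/\log q_k-1\sim j(k)^{-1/2}$, and (\ref{scales}) follows.

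For $k\geq1$ write $c_k=q_k(u_k,1)$. Then $u_1=0$ and $u_k-u_{k+1}=D_k/(q_kq_{k+1})$. So $u_k$ converges to some $u\in[-1,1]$, and
\begin{equation}\label{uk}
|u-u_k|\leq\frac2{q_kq_{k+1}} .
\end{equation}
On $h_{-u}X$ the core of $Z_k$ is $(\delta_k,q_k)$, where $\delta_k=q_k(u_k-u)$. Since $\nn_k$ is $\theta_k$-thin, (H1) holds.

Apply $\mathrm{diag}(q_{k+1},1/q_{k+1})$ to $h_{-u}X$. The node $\nn_k$ becomes the image of its normalized representative under
\[
\Gamma=\begin{pmatrix}1+\alpha\beta&\beta\\ \alpha&1\end{pmatrix},\qquad
\alpha=\frac{q_k}{D_kq_{k+1}},\quad\beta=q_{k+1}\delta_{k+1}.
\]
By (\ref{qk}) and (\ref{uk}), $|\alpha|,|\beta|\leq E_k^{-97}$. So Lemma \ref{local} applies, with $B\leq E_k$. Undoing the diagonal matrix, we obtain (H3) and (H4) at index $k$, and (H2) at index $k+1$.

\smallskip
\emph{Dimension.} Consider two regular sequences which first differ at index $k$, and mark the second by tildes. The nodes $\nn_k$ and $\tilde\nn_k$ are different iterates of one node under $R_G$. So their twist is at least $1/E_k$ in absolute value. By (\ref{twist}),
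\[
|u_{k+1}-\tilde u_{k+1}|=\frac{|D_k\tilde D_k\tw(\nn_k,\tilde\nn_k)|}{q_{k+1}\tilde q_{k+1}}\geq\frac{E_k^{-3}}{q_{k+1}\tilde q_{k+1}} .
\]
By (\ref{qk}) and (\ref{uk}), both $|u-u_{k+1}|$ and $|\tilde u-\tilde u_{k+1}|$ are at most $2E_k^{-94}/(q_{k+1}\tilde q_{k+1})$. Therefore
\[
|u-\tilde u|\geq\rho_k:=\tfrac12E_k^{-3}\prod_{i\leq k}(M_iE_i^2)^{-2}=e^{-(2+o(1))t_k},
\]
where we used $t_{k+1}\sim t_k$. The numbers $\rho_k$ decrease. So the regular sequences whose limit $u$ lies in a given interval of length $r\in[\rho_{k+1},\rho_k)$ share their first $k$ entries. Their probability is at most
\[
\prod_{i\leq k}M_i^{-1}=e^{-(1+o(1))t_k}=r^{1/2+o(1)}.
\]
The mass distribution principle concludes the proof.
\end{proof}

\section{Reduction to special flows}

\paragraph{Return times.}
Let $\eta\in\UU$ follow the vertical direction of $X$. Take a standard section, and push it slightly along the vertical so that its closure avoids the zeros. The flow of $\eta$ is a special flow over the corresponding IET. We recall the classical form of the roof (cf.\ \cite{Ko76}).

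Near a saddle $p$, choose Morse coordinates with $\eta=d(xy)$ and $\mu=V\,dx\wedge dy$, $V>0$. Then $C_p=V(0)$. The orbit $xy=h>0$ crosses a small square $[0,a]^2$ in time $\int_{h/a}^aV(x,h/x)\,dx/x$. Write $V=V(0)+xV_1+yV_2$, with $V_1,V_2$ smooth. This time then equals
\[
C_p\log\frac{a^2}h+\int_{h/a}^aV_1(x,h/x)\,dx+\int_{h/a}^aV_2(h/y,y)\,dy .
\]
The last two terms have derivative $O(|\log h|)$, so they have bounded variation. The same holds in all four sectors, and each sector contains one prong.

Up to a function of bounded variation, the return time is therefore the sum of $|w_\sigma|\log(r_0/\rho)$ over the crossings of the segments $\sigma[r_0]$. Here $\rho$ is the distance from the crossing to the zero, and the weights are those of \S\ref{growth}, formed with the constants of the saddles. So the roof has logarithmic singularities. They are symmetric because $\sum w_\sigma=0$.

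\begin{proof}[Proof of Theorem \ref{lower}]
If a mixing form follows the vertical direction of $X$, then $X$ diverges on average, by Theorem \ref{upper} and Lemma \ref{doa}. On every surface, the directions which diverge on average have dimension at most $\frac12$ \cite{AAEKMU}. This gives the upper bound.

Suppose next that $X$ has a hiding sequence and no vertical saddle connection. Let $\eta$ follow the vertical direction, with $C_p\neq C_{p'}$. By Proposition \ref{shear}, $T$ is ergodic. Let $\ell$ be the flat length of the section, and take $z$ in a thin rectangle above it, with base point $x$. The number $n$ of returns up to flat time $t$ satisfies $n/t\to\ell$ almost everywhere. By the description of the roof,
\[
S_nf_0'(x)=\ell\,\mathcal S_t(z)+O(t),
\]
apart from the contribution of the last incomplete return, which is bounded in measure. Proposition \ref{shear} and Remark \ref{stop} give $S_Nf_0'/(N\log N)\to C_{p'}-C_p$ in measure. By Lemma \ref{mix}, $\eta$ is mixing. So the vertical direction is $(p,p')$-mixing.

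The set of $(p,p')$-mixing directions is equivariant under $\SL$, and only countably many directions contain saddle connections. Apply the matrices in a small neighbourhood of the identity to the surfaces of Proposition \ref{tree}. We obtain a set $\mathcal G\subset\HH$ of positive measure. On each surface of $\mathcal G$, the $(p,p')$-mixing directions within angle $\pi/3$ of the vertical have dimension at least $\frac12$.

By (T1), for almost every $X$ and every rotation $\Gamma$ by a rational angle, we have $g_t\Gamma X\in\mathcal G$ for arbitrarily large $t$. The cone of angle $\pi/3$ on $g_t\Gamma X$ corresponds diffeomorphically to an arc of size $O(e^{-2t})$ about the vertical of $\Gamma X$. Every open arc of directions of $X$ contains one of these arcs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The flow of each $\eta\in\UU$ is minimal. By Calabi's theorem \cite{Ca}, $\eta$ is then harmonic for some metric. So $\eta=\mathrm{Re}\,\omega$ for an Abelian differential $\omega$ with simple zeros.

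If $\eta$ is mixing, Theorem \ref{upper} shows that the IET $(\lambda,\pi)$ on a standard section is not well spaced. Here $d=4g-3$, and $\lambda\in\R^d_+$ is the coordinate vector of $\Per(\eta)$ for an integral basis of $H_1(S,\Sigma;\mathbb Z)$. There are countably many bases and permutations. So the upper bound follows from Lemma \ref{doa} and Proposition \ref{dimprop}.

For the lower bound, take $\eta\in\mathcal V$. After pulling it back by a diffeomorphism close to the identity and fixing $\Sigma$, we may assume $C_p\neq C_{p'}$. Write $\eta=\mathrm{Re}\,\omega$ as above. Choose closed forms $\xi_1,\dots,\xi_d$ which vanish near $\Sigma$ and represent a basis of $H^1(S,\Sigma;\R)$. For small $a,b\in\R^d$, the forms
\[
\omega_{a,b}=\omega+\sum_j(a_j+\sqrt{-1}\,b_j)\,\xi_j
\]
define translation surfaces $X_{a,b}$, which fill a chart of period coordinates. The form $\eta_a=\eta+\sum a_j\xi_j$ follows the vertical direction of $X_{a,b}$ and has the same saddle constants as $\eta$. If $a$ is small and that direction is $(p,p')$-mixing, then $\eta_a$ is a mixing element of $\mathcal V$.

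By Fubini's theorem, we can fix $b$ such that Theorem \ref{lower} applies to $X_{a,b}$, rescaled to area one, for almost every $a$. Let $v\neq0$ be the coordinate vector of $[\mathrm{Im}\,\omega_{0,b}]$. Then $h_uX_{a,b}=X_{a+uv,b}$ for small $u$. So the set $\mathcal M$ of those $a$ for which $\eta_a$ is a mixing element of $\mathcal V$ meets a positive measure set of lines parallel to $v$ in sets of dimension at least $\frac12$.

For $0<s<1$, the slicing inequality \cite[Theorem 7.7]{Mat} bounds the upper integral of the $s$-dimensional Hausdorff measures of these slices by a constant times the $(d-1+s)$-dimensional measure of $\mathcal M$. Hence $\dim_H\mathcal M\geq d-\frac12$. Since $\Per(\eta_a)=\Per(\eta)+a$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ietcor}]
The upper bound follows from Theorem \ref{upper} and the form of the return times. For the lower bound, repeat the last slicing argument in the period coordinates $(\lambda,\tau)$ of the suspensions of $\pi$, in which $h_u(\lambda,\tau)=(\lambda+u\tau,\tau)$. For a suitable $\tau$, the set of $\lambda\in\R^d_+$ whose vertical direction is $(p,p')$-mixing has dimension at least $d-\frac12$. Each of these directions is followed by a mixing element of $\UU$. The radial projection of this set to $\Delta_{d-1}$ has dimension at least $d-\frac32$.
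\end{proof}

\begin{thebibliography}{AAEKMU}\small

\bibitem[AAEKMU]{AAEKMU} H. Al-Saqban, P. Apisa, A. Erchenko, O. Khalil, S. Mirzadeh, C. Uyanik, Exceptional directions for the Teichm\"uller geodesic flow and Hausdorff dimension, \emph{J. Eur. Math. Soc.} 23 (2021).

\bibitem[AM]{AM} P. Apisa, H. Masur, Divergent on average directions of Teichm\"uller geodesic flow, \emph{J. Eur. Math. Soc.} 24 (2022).

\bibitem[AG]{AG} A. Avila, S. Gou\"ezel, Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow, \emph{Ann. of Math.} 178 (2013).

\bibitem[BU]{BU} P. Berk, C. Ulcigrai, Disjointness of rescalings of smooth area preserving flows on surfaces, arXiv:2606.10714.

\bibitem[Bo]{Bo} M. Boshernitzan, A condition for minimal interval exchange maps to be uniquely ergodic, \emph{Duke Math. J.} 52 (1985).

\bibitem[Ca]{Ca} E. Calabi, An intrinsic characterization of harmonic one-forms, in \emph{Global Analysis (Papers in Honor of K. Kodaira)}, 1969.

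\bibitem[CM]{CM} J. Chaika, H. Masur, The set of non-uniquely ergodic $d$-IETs has Hausdorff codimension $1/2$, \emph{Invent. Math.} 222 (2020).

\bibitem[CW]{CW} J. Chaika, A. Wright, A smooth mixing flow on a surface with nondegenerate fixed points, \emph{J. Amer. Math. Soc.} 32 (2019).

\bibitem[Ch]{Ch} Y. Cheung, Hausdorff dimension of the set of nonergodic directions, \emph{Ann. of Math.} 158 (2003).

\bibitem[EM]{EM} A. Eskin, H. Masur, Asymptotic formulas on flat surfaces, \emph{Ergodic Theory Dynam. Systems} 21 (2001).

\bibitem[FKU]{FKU} K. Fr\c{a}czek, A. Kanigowski, C. Ulcigrai, Singularity of the spectrum of typical minimal smooth area-preserving flows in any genus, arXiv:2505.13193.

\bibitem[Ka]{Ka} A. Katok, Interval exchange transformations and some special flows are not mixing, \emph{Israel J. Math.} 35 (1980).

\bibitem[Ko75]{Ko75} A. V. Kochergin, Mixing in special flows over a shifting of segments and in smooth flows on surfaces, \emph{Mat. Sb.} 96 (1975).

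\bibitem[Ko76]{Ko76} A. V. Kochergin, Nonsingular saddle points and the absence of mixing, \emph{Mat. Zametki} 19 (1976).

\bibitem[Ko07]{Ko07} A. V. Kochergin, Nondegenerate saddle points and the absence of mixing II, \emph{Mat. Zametki} 81 (2007).

\bibitem[KZ]{KZ} M. Kontsevich, A. Zorich, Connected components of the moduli spaces of Abelian differentials with prescribed singularities, \emph{Invent. Math.} 153 (2003).

\bibitem[Ma82]{Ma82} H. Masur, Interval exchange transformations and measured foliations, \emph{Ann. of Math.} 115 (1982).

\bibitem[Ma92]{Ma92} H. Masur, Hausdorff dimension of the set of nonergodic foliations of a quadratic differential, \emph{Duke Math. J.} 66 (1992).

\bibitem[Mat]{Mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem[MW]{MW} Y. Minsky, B. Weiss, Cohomology classes represented by measured foliations, and Mahler's question for interval exchanges, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 47 (2014).

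\bibitem[Sch]{Sch} D. Scheglov, Absence of mixing for smooth flows on genus two surfaces, \emph{J. Mod. Dyn.} 3 (2009).

\bibitem[SK]{SK} Ya. G. Sinai, K. M. Khanin, Mixing for some classes of special flows over rotations of the circle, \emph{Funct. Anal. Appl.} 26 (1992).

\bibitem[Ul07]{Ul07} C. Ulcigrai, Mixing of asymmetric logarithmic suspension flows over interval exchange transformations, \emph{Ergodic Theory Dynam. Systems} 27 (2007).

\bibitem[Ul09]{Ul09} C. Ulcigrai, Weak mixing for logarithmic flows over interval exchange transformations, \emph{J. Mod. Dyn.} 3 (2009).

\bibitem[Ul11]{Ul11} C. Ulcigrai, Absence of mixing in area-preserving flows on surfaces, \emph{Ann. of Math.} 173 (2011); arXiv:0901.4764.

\bibitem[Ve82]{Ve82} W. A. Veech, Gauss measures for transformations on the space of interval exchange maps, \emph{Ann. of Math.} 115 (1982).

\bibitem[Ve98]{Ve98} W. A. Veech, Siegel measures, \emph{Ann. of Math.} 148 (1998).

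\bibitem[We]{We} Y. Wei, Nonergodic directions and arbitrarily slow divergence for typical surfaces in $\mathcal H_1(1,1)$, arXiv:2612.03787.

\end{thebibliography}
\end{document}
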